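\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\g{{\gamma}}
\def\G{{\Gamma}}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\slr}{\operatorname{SL}_2(\RR)}
\newcommand{\psl}{\operatorname{PSL}_2(\RR)}

\begin{document}
\title[The largest Dirac gap on hyperbolic surfaces]{The largest spectral gap of the spin Dirac operator on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

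\begin{abstract}
We determine how large the spectral gap of the spin Dirac operator can be on a hyperbolic surface of finite area. The maximum $\Lambda$ is attained only by the thrice-punctured sphere, with the spin structure which is non-trivial along its three cusps, and $2<\Lambda<2.12$. In every genus $g\geq 2$, the gaps of closed spin hyperbolic surfaces fill exactly the interval $[0,\Lambda)$. Hence the bass note spectrum of the spin Laplacian on closed hyperbolic surfaces is $[0,\Lambda^2]$. We also obtain the sharp upper bound for the gap on closed surfaces of genus at least $2$ and curvature at least $-1$. The main step is a comparison between the collar of a short geodesic with spin holonomy $-1$ and a pair of cusps. The constant $\Lambda$ is located with the Selberg trace formula for the Dirac operator.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the size of the gap around $0$ in the spectrum of the Dirac operator on a hyperbolic surface. It belongs to Sarnak's programme \cite{Sarnak} of describing \emph{bass note spectra}, that is, the sets of lowest eigenvalues which occur in a family of locally uniform geometries. For the scalar Laplacian on closed hyperbolic surfaces, the highest bass note is conjectured to be that of the Bolza surface, see Petri's survey \cite{Petri}. The best value in genus $g$ tends to $1/4$ as $g\to\infty$, by the work of Huber and of Hide and Magee \cite{HideMagee}.

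Less was known for spinors. Gesteau, Pal, Simmons-Duffin and Xu \cite{GPSX} used the conformal bootstrap to bound the first non-zero Dirac eigenvalue of spin orbifolds, assuming a lower bound on the gap of the Laplacian. Adve and Giri \cite{AdveGiri} defined the bass note spectrum of the spin Laplacian on closed hyperbolic surfaces. They noted that it is bounded, because every such surface contains a disc of a fixed radius, and they constructed a tower of arithmetic surfaces whose Dirac gaps stay above an unspecified constant $c>0$. They also observed that the gap tends to $0$ along any sequence containing larger and larger discs, which rules out the usual random and congruence constructions. The highest bass note, and the best gap in large genus, were left undetermined.

We solve both problems, starting from the degeneration theory of the Dirac operator. B\"ar \cite{Bar} proved that a surface with cusps has discrete Dirac spectrum exactly when the spin structure is non-trivial along every cusp. Pf\"affle \cite{Pfaffle} showed that the eigenvalues converge when one pinches geodesics along which the spin structure is non-trivial. Stan \cite{Stan} expressed this condition by a class function $\varepsilon$ taking the value $-1$. He found that the resulting alternating signs make a pinched geodesic contribute to the trace formula, in the limit, exactly as two cusps do. See \cite{AMS} for finer asymptotics.

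Our main point is that this limit statement has a one-sided counterpart which holds far from the limit, for all geodesics of length up to $\pi/2$. It allows us to reduce an arbitrary surface, one geodesic at a time, to the thrice-punctured sphere. We now state the results.

\subsection{A sharp upper bound}
Surfaces are connected and oriented. A \emph{hyperbolic surface} is complete, of curvature $-1$ and of finite area; it may be closed.

\begin{definition}
The \emph{gap} of a spin surface $M$ is $\lambda(M):=\inf\{|\xi|:\xi\in\spec \D\}$.
\end{definition}

As in \cite{AdveGiri}, the gap vanishes if $M$ has harmonic spinors. Let $Y$ be the hyperbolic thrice-punctured sphere, endowed with the unique spin structure which is non-trivial along all three cusps, and set
\[
\Lambda:=\lambda(Y).
\]

\begin{theorem}\label{mainTheorem}
Every spin hyperbolic surface $M$ satisfies $\lambda(M)\leq\Lambda$. Equality holds only if $M$ is $Y$, with the spin structure above. Moreover, $2<\Lambda<2.12$.
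\end{theorem}

This is a spectral analogue of Yamada's theorem \cite{Yamada}, according to which the thrice-punctured sphere minimizes the radius of the largest embedded disc. We do not know a closed formula for $\Lambda$.

\subsection{The bass note spectrum}
The same constant is optimal for closed surfaces, in each genus separately.

\begin{theorem}\label{bassTheorem}
For every $g\geq 2$,
\[
\{\lambda(M): M \text{ is a closed spin hyperbolic surface of genus } g\}=[0,\Lambda).
\]
In particular, the bass note spectrum $\operatorname{Bass}^{\mathrm{spin}}_{\mathrm{hyp}}$ of \cite{AdveGiri}, defined as the closure of the set of all $\lambda(M)^2$ with $M$ closed, equals $[0,\Lambda^2]$.
\end{theorem}

So, unlike for the Laplacian, the best gap does not depend on the genus and is never attained. The spin Selberg zeta function vanishes at $\frac12\pm i\xi$ for every Dirac eigenvalue $\xi$ \cite[Section 6]{Stan}. Thus on a closed surface it always has a zero on the critical line at height less than $\Lambda$, and no smaller height will do. The finer question in \cite{AdveGiri} about the bass notes of \emph{arithmetic} surfaces is not treated here.

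\subsection{Variable curvature}
Qiu, Shi and Wu \cite{QSW} compare the Dirac eigenvalues of a metric of curvature at least $-1$ with those of the conformal hyperbolic metric. Together with our results, this principle gives a bound which involves neither the conformal class nor the genus.

\begin{theorem}\label{curvatureTheorem}
Let $M$ be a closed Riemannian spin surface of genus $g\geq 2$ with Gauss curvature at least $-1$. Then $\lambda(M)<\Lambda$, and for no $g$ can the constant be lowered.
\end{theorem}

\subsection{The method}
In Section \ref{sectionSphere} we apply Stan's trace formula on $Y$ to locate $\Lambda$. In Section \ref{sectionGrafting} we cut a surface along a short geodesic with $\varepsilon=-1$ and attach infinite cylinders. A low eigenspinor of the new surface is then carried back to the old one, one Fourier mode at a time, without increasing its energy. In Section \ref{sectionThick} we show that every surface other than $Y$ which has no short geodesics has gap below $2$. The theorems are deduced in Section \ref{sectionApplications}. All decimal constants come from evaluating elementary functions at finitely many given points.

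\section{The Dirac operator}
\subsection{The class function}
A spin structure on $M=\G\backslash\HH$ is a lift of $\G\subset\psl$ to $\slr$. For $\g\neq 1$, let $\varepsilon(\g)\in\{\pm1\}$ be the sign of the trace of the lift of $\g$. If $\g$ is hyperbolic, this is the holonomy of the spinor bundle along the corresponding closed geodesic \cite[Section 2]{Stan}. A cusp is \emph{non-trivial} if $\varepsilon=-1$ on its primitive parabolic element. By \cite{Bar}, the spectrum of $\D$ is discrete if all cusps are non-trivial, and equals $\RR$ otherwise.

The fundamental group of $Y$ is the image of $\G(2)$ in $\psl$, which is free on two parabolic generators. We lift them to
\[
A=-\begin{bmatrix}1&2\\0&1\end{bmatrix},\qquad B=-\begin{bmatrix}1&0\\2&1\end{bmatrix}.
\]
The third cusp corresponds to $AB^{-1}$, which also has trace $-2$. This is the spin structure on $Y$.

\begin{lemma}\label{crossingLemma}
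If $a,b\in\G$ are hyperbolic with crossing axes, then $\varepsilon$ takes the value $1$ on at least one of $a$, $b$, $ab$.
\end{lemma}
\begin{proof}
Let $x,y,z$ be the traces of the three lifts. As the axes cross, the trace of the commutator is less than $2$. This trace equals $x^2+y^2+z^2-xyz-2$, so $xyz>0$.
\end{proof}

\subsection{The Rayleigh quotient}
Let $z=x+iy$ be a conformal coordinate in which the metric is $\rho^2|dz|^2$. The bundle $S^+$ of positive spinors is a square root of the canonical bundle. For $\psi=f(dz)^{1/2}$ we have
\begin{equation}\label{norms}
\|\psi\|^2=\int\rho|f|^2\,dxdy,\qquad \|\D\psi\|^2=\int\rho^{-1}|2\partial_{\bar z}f|^2\,dxdy.
\end{equation}
The number $\lambda(M)^2$ is the infimum of $\|\D\psi\|^2/\|\psi\|^2$ over compactly supported Lipschitz positive spinors. By completeness, these are dense in the domain of $\D$ on $S^+$. We set
\[
Q_M(\psi):=\|\D\psi\|^2-\Lambda^2\|\psi\|^2.
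\]
Then $\lambda(M)<\Lambda$ as soon as $Q_M$ takes a negative value. By \eqref{norms}, the integrand of $Q_M$ \emph{decreases when $\rho$ increases}.

An eigenspinor of $\D^-\D^+$ with eigenvalue $\xi^2>0$ is the first component of a solution of
\[
2\partial_{\bar z}f=\xi\rho h,\qquad -2\partial_zh=\xi\rho f.
\]
The map $(f,h)\mapsto(\bar h,-\bar f)$ preserves solutions, is antilinear, and squares to $-1$. Hence the positive eigenvalues of $\D^-\D^+$ have even multiplicity. This is the well-known Kramers degeneracy.

\subsection{Collars and cusps}
Around a closed geodesic $\g$ of length $l$ we use the model
\[
\rho=\frac1{\sin x},\qquad 0<x<\pi,\qquad y\in\RR/l\ZZ.
\]
The geodesic is $\{x=\pi/2\}$, and the signed distance $r$ from it satisfies $\sinh r=-\cot x$ and $\cosh r=\rho$. Since $(dz)^{1/2}$ is parallel along $\g$, spinors satisfy $f(x,y+l)=\varepsilon(\g)f(x,y)$. Therefore
\[
f=\sum_kF_k(x)e^{-iky},\qquad
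k\in\tfrac{2\pi}{l}\ZZ\ \text{ if }\varepsilon(\g)=1,\qquad
k\in\tfrac{2\pi}{l}\left(\ZZ+\tfrac12\right)\ \text{ if }\varepsilon(\g)=-1.
\]
For any density $\rho$ which depends only on $x$, the quadratic form splits as $l\sum_kq_k^\rho(F_k)$, where
\[
q_k^\rho(F):=\int\left(\rho^{-1}|F'+kF|^2-\Lambda^2\rho|F|^2\right)dx.
\]
A cusp is described in the same way, with $\rho=1/x$.

For a simple closed geodesic $\g$, let $w(\g)$ be the largest $w$ such that the collar $\{|r|<w\}$ is embedded. The following facts are standard.

\begin{lemma}\label{widthLemma}
Let $M$ be a hyperbolic surface.
\begin{enumerate}
\item A simple closed geodesic $\g$ of length $l$ satisfies at least one of the following:
\begin{enumerate}
\item $\sinh w(\g)\sinh(l/4)\geq1$;
\item $\g$ lies in a one-holed torus, bounded by a geodesic of length $c>0$ or by a cusp $(c=0)$, and $\sinh w(\g)\sinh(l/2)=\cosh(c/4)$.
\end{enumerate}
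In particular $\sinh w(\g)\sinh(l/2)\geq1$, and \emph{(a)} holds if $\g$ is separating.
\item The largest embedded horoball neighbourhood of a cusp has area
\[
2\cosh(l_1/2)+2\cosh(l_2/2),
\]
where $l_1,l_2$ are the other two boundary lengths of some pair of pants containing this cusp. Here cusps have length $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The widest collar touches itself. This gives a simple geodesic arc $\eta$ of length $2w$, orthogonal to $\g$ at both ends.

Suppose that $\eta$ leaves and returns on the same side of $\g$. Then $\g\cup\eta$ determines a pair of pants with boundary lengths $l,l_1,l_2$. The arc $\eta$ divides $\g$ into arcs of lengths $s_1,s_2$. The formula for right-angled pentagons \cite[Chapter 2]{Buser} gives $\sinh w\sinh(s_j/2)=\cosh(l_j/2)$. One of the $s_j$ is at most $l/2$, so (a) holds.

Otherwise $\g\cup\eta$ determines a one-holed torus. Cutting it along $\g$ gives a pair of pants with boundary lengths $l,l,c$, in which $\eta$ joins the two copies of $\g$. The hexagon formula reads $\cosh(c/2)=\sinh^2(l/2)\cosh(2w)-\cosh^2(l/2)$, which is (b).

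For a cusp we argue as in the first case. Each of the four pentagons now has an ideal vertex, and it cuts an arc of length $\cosh(l_j/2)$ out of the maximal horocycle. The length of this horocycle equals the area it bounds.
\end{proof}

\section{The trace formula on the thrice-punctured sphere}\label{sectionSphere}
We use the following result, which extends the formula of Bolte and Stiepan \cite{BolteStiepan} for closed surfaces.

\begin{theorem}[{\cite[Section 4]{Stan}}]\label{traceFormula}
Let $M$ be a spin hyperbolic surface with $\kappa$ cusps, all non-trivial, and let $\xi_j^2$ be the eigenvalues of $\D^-\D^+$. Let $v$ be even, and put $u(\xi)=\int_\RR v(t)e^{-i\xi t}dt$. Assume that $v(t)=O(e^{-(1/2+\epsilon)|t|})$ and $|\xi|^{2+\epsilon}u\in L^1(\RR)$ for some $\epsilon>0$. Then
\[
\sum_ju(\xi_j)=\frac{\area(M)}{4\pi}\int_\RR\xi u(\xi)\coth(\pi\xi)d\xi+\sum_{[\mu]}\sum_{n\geq1}\frac{l(\mu)\varepsilon^n(\mu)v(nl(\mu))}{2\sinh(nl(\mu)/2)}-\kappa\log(2)v(0),
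\]
where $[\mu]$ runs over the primitive hyperbolic conjugacy classes.
\end{theorem}

Locating eigenvalues with compactly supported functions $v$ is a method of Booker and Str\"ombergsson \cite{BS}, applied to Dirac operators in \cite{GPSX}. On $Y$ it is very effective, because the shortest geodesic is long and the negative cusp term is large.

\begin{proposition}\label{enclosure}
We have $2<\Lambda<2.12$. In particular $\Lambda^2<9/2$.
\end{proposition}
\begin{proof}
Traces in $\G(2)$ are congruent to $2$ modulo $4$. So all closed geodesics of $Y$ have length at least $2\arccosh3>7/2$. For $v$ supported in $[-7/2,7/2]$, Theorem \ref{traceFormula} therefore becomes
\begin{equation}\label{traceY}
\sum_ju(\xi_j)=\int_0^\infty\left(\xi-\frac{3\log2}{\pi}+\frac{2\xi}{e^{2\pi\xi}-1}\right)u(\xi)d\xi.
\end{equation}
Consider the function
\[
j(x):=\frac{48J_3(x)}{x^3}=1-\frac{x^2}{16}+\frac{x^4}{640}-\frac{x^6}{46080}+\dots
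\]
It is the Fourier transform of the probability measure proportional to $(1-t^2)^{5/2}dt$ on $[-1,1]$. Hence $|j|\leq1$ and $j(x)\geq1-x^2/16$. Put $a=7/4$ and $u(\xi)=j(a\xi)^2$. Then $1-a^2\xi^2/8\leq u\leq1$ and $u=O(|\xi|^{-7})$, so \eqref{traceY} applies both to $u$ and to $\xi^2u$.

The Weber--Schafheitlin formula \cite[\S13.41]{Watson} expresses the integrals we need through Euler's Gamma function:
\[
\int_0^\infty\frac{J_3(x)^2}{x^s}dx=\frac{\Gamma(s)\,\Gamma(\frac{7-s}2)}{2^s\,\Gamma(\frac{1+s}2)^2\,\Gamma(\frac{7+s}2)},\qquad 0<s<7.
\]
The moments $m_n:=\int_0^\infty\xi^nu\,d\xi$ are thus
\[
m_0=\frac{131072}{17325\pi a},\qquad m_1=\frac{18}{5a^2},\qquad m_2=\frac{8192}{315\pi a^3},\qquad m_3=\frac{24}{a^4}.
\]
This gives
\[
m_1-\frac{3\log2}{\pi}m_0=0.26466\ldots,\qquad m_3-\frac{3\log2}{\pi}m_2=1.53655\ldots
\]
The measure $2\xi(e^{2\pi\xi}-1)^{-1}d\xi$ on $(0,\infty)$ has mass $1/12$ and second moment $1/120$. Its contribution to \eqref{traceY} therefore lies between $\frac1{12}-\frac{a^2}{960}$ and $\frac1{12}$ for $u$, and is at most $\frac1{120}$ for $\xi^2u$. Consequently
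\[
0.3447<\sum_ju(\xi_j)<0.3481,\qquad \sum_j\xi_j^2u(\xi_j)<1.545.
\]
Since $u\geq0$, we get $\Lambda^2<1.545/0.3447<2.12^2$.

For the lower bound, note that $0$ is not an eigenvalue, because $u(0)=1$. So $\Lambda^2$ has multiplicity at least $2$, and $2u(\Lambda)<0.3481$. The function $j$ decreases on $[0,7/2]$, since $j'=-48J_4(x)/x^3$. The four displayed terms of its alternating series give $j(7/2)>0.428$. Hence $2u>0.366$ on $[0,2]$, and $\Lambda>2$.
\end{proof}

\section{Grafting along a short geodesic}\label{sectionGrafting}
\subsection{Comparing a collar with a cusp}
We study the forms $q_k^\rho$ through the Pr\"ufer equation
\begin{equation}\label{prufer}
\theta'=k\sin2\theta-\Lambda\rho.
\end{equation}
It is the equation for the argument of a real solution $(F,G)=N(\cos\theta,\sin\theta)$ of the system
\begin{equation}\label{system}
F'+kF=\Lambda\rho G,\qquad -G'+kG=\Lambda\rho F.
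\end{equation}
If $\theta$ solves \eqref{prufer} for $k$, then $\theta-\pi/2$ solves it for $-k$. We first treat the cusp.

\begin{lemma}\label{cuspAngle}
Let $m,a>0$ with $ma\geq3/2$. The equation $\vartheta'=m\sin2\vartheta-\Lambda/x$ has a solution on $[a,\infty)$ such that
\[
0<\vartheta(x)\leq\frac{\Lambda}{2mx}<\frac\pi4.
\]
\end{lemma}
\begin{proof}
Put $b=\Lambda/(2mx)$. Since $\Lambda^2<9/2\leq3mx$, we have
\[
m\sin2b-\frac\Lambda x\geq-\frac43mb^3=-\frac{\Lambda^3}{6m^2x^3}>-\frac{\Lambda}{2mx^2}=b'.
\]
Also, $\vartheta'<0$ wherever $\vartheta=0$. So a solution which is followed in the direction of decreasing $x$ cannot leave the region $0\leq\vartheta\leq b$. Take the solution vanishing at $x=X$, and let $X\to\infty$ along a subsequence. The limit has no zeros, since it would become negative just after one.
\end{proof}

The collar has a larger density than the cusp, so its angle turns faster. The next lemma measures this.

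\begin{lemma}\label{collarAngle}
Let $m\geq\pi/2$. Put $a=3/4$ if $m\geq2$, and $a=1$ if $m<2$. With $\vartheta$ as in Lemma \ref{cuspAngle}, let $\varphi$ solve
\[
\varphi'=m\sin2\varphi-\frac{\Lambda}{\sin x},\qquad \varphi(a)=\vartheta(a).
\]
If $m\geq2$, then $\varphi$ reaches $0$ at some $x\leq1.32$ and reaches $-\pi/2$ at some $x\leq1.82$. If $m<2$, it reaches $-\pi/2$ at some $x\leq2.54$.
\end{lemma}
\begin{proof}
While $-\pi/2\leq\varphi\leq0$ we have $-\varphi'\geq\min(m,2)(1+|\sin2\varphi|)$. Since
\[
\int_0^{\pi/2}\frac{dt}{1+\sin2t}=1,
\]
the passage from $0$ to $-\pi/2$ takes an interval of length at most $1/\min(m,2)$. It remains to locate the first zero of $\varphi$.

Assume $m\geq2$, and suppose that $\varphi>0$ on $[3/4,1.32]$. The difference $\delta:=\vartheta-\varphi$ vanishes at $3/4$ and satisfies
\[
\delta'=2m\cos(\vartheta+\varphi)\sin\delta+\Lambda h(x),\qquad h(x):=\frac1{\sin x}-\frac1x.
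\]
The function $h$ is positive and increasing. Thus $\delta\geq0$, and
\begin{equation}\label{angleSum}
0<\vartheta+\varphi=2\vartheta-\delta\leq\frac{\Lambda}{2x}-\delta<\frac\pi2.
\end{equation}
It follows that $\delta$ is increasing and
\begin{equation}\label{deltaUpper}
\delta(1.32)<\vartheta(1.32)\leq\frac{\Lambda}{5.28}<0.19\Lambda.
\end{equation}
In particular $\delta<0.402$, so $2m\sin\delta\geq3.89\,\delta$. Keeping only the last term in the equation for $\delta$, we find
\[
\delta(1)\geq\Lambda\int_{3/4}^1h\,dx=\Lambda\log\frac{3\tan(1/2)}{4\tan(3/8)}>0.04\Lambda.
\]
We continue in two steps. On an interval $[x_0,x_1]$ with $\delta(x_0)\geq d\Lambda$, inequality \eqref{angleSum} gives $\vartheta+\varphi\leq\omega$ for any $\omega\geq2.12(\frac1{2x_0}-d)$. Hence $\delta'\geq c\delta+h_0\Lambda$ whenever $c\leq3.89\cos\omega$ and $h_0\leq h(x_0)$. Therefore
\[
\frac{\delta(x_1)}{\Lambda}\geq\left(d+\frac{h_0}c\right)e^{c(x_1-x_0)}-\frac{h_0}c.
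\]
We use the following values.
\[
\begin{array}{c|cccc|c}
[x_0,x_1]&d&\omega&c&h_0&\text{lower bound for }\delta(x_1)/\Lambda\\ \hline
{[1,\,1.15]}&0.04&0.976&2.17&0.188&0.088\\
{[1.15,\,1.32]}&0.088&0.736&2.88&0.225&0.192
\end{array}
\]
The last entry contradicts \eqref{deltaUpper}. So $\varphi$ vanishes at some $x\leq1.32$, and it reaches $-\pi/2$ at most $1/2$ later.

Now assume $\pi/2\leq m<2$. Initially $m\varphi\leq\Lambda/2<1.06$. As long as $0\leq m\varphi\leq1.06$, concavity of the sine gives $m\sin2\varphi\leq2\sin(m\varphi)$, and so $-\varphi'\geq2-2\sin(m\varphi)>0$. Thus $\varphi$ reaches $0$ within an interval of length
\[
\frac1{2m}\int_0^{1.06}\frac{dt}{1-\sin t}=\frac1{2m}\left(\frac{1+\sin1.06}{\cos1.06}-1\right)<\frac{2.836}{2m}.
\]
It reaches $-\pi/2$ before $1+4.836/(2m)\leq1+4.836/\pi<2.54$.
\end{proof}

For $|k|\geq\pi/2$ we define
\[
b_k:=\begin{cases}1.32&\text{if }k\leq-2,\\1.82&\text{if }k\geq2,\\2.54&\text{if }|k|<2.\end{cases}
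\]
We shall use the fact that $b_k+b_{-k}<\pi$ for $|k|\geq2$.

\begin{proposition}\label{modeReplacement}
Let $|k|\geq\pi/2$, and let $F$ be a smooth function with compact support in $[3/4,\infty)$. There exists a Lipschitz function $\tilde F$ on $[3/4,\pi)$ such that
\[
\tilde F(3/4)=F(3/4),\qquad \tilde F=0\text{ on }[b_k,\pi),\qquad q_k^{1/\sin x}(\tilde F)\leq q_k^{1/x}(F).
\]
\end{proposition}
\begin{proof}
Let $m=|k|$, and take $a,\vartheta,\varphi$ from Lemma \ref{collarAngle}. If $a=1$, we put $\tilde F=F$ on $[3/4,1]$. This is harmless because $1/\sin x\geq1/x$. It remains to work on $x\geq a$.

Let $\theta=\vartheta$ if $k>0$, and $\theta=\vartheta-\pi/2$ if $k<0$. In both cases $\theta$ solves \eqref{prufer} with $\rho=1/x$. The function $p=\tan\theta$ is finite on $[a,\infty)$ and satisfies $p'=2kp-\Lambda\rho(1+p^2)$. This gives the Picone identity
\[
\rho^{-1}|F'+kF|^2-\Lambda^2\rho|F|^2=\rho^{-1}|F'+kF-\Lambda\rho pF|^2+\left(\Lambda p|F|^2\right)'.
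\]
So the contribution of $[a,\infty)$ to $q_k^{1/x}(F)$ is at least $-\Lambda p(a)|F(a)|^2$.

Next, let $(F_0,G_0)$ solve \eqref{system} with $\rho=1/\sin x$ and initial value $(1,p(a))$ at $a$. Its argument is $\varphi$ if $k>0$, and $\varphi-\pi/2$ if $k<0$. By Lemma \ref{collarAngle}, $F_0$ vanishes at some point $x_*\leq b_k$. By \eqref{system},
\[
\int_a^{x_*}\left(\rho^{-1}(F_0'+kF_0)^2-\Lambda^2\rho F_0^2\right)dx=\Lambda\int_a^{x_*}(F_0G_0)'dx=-\Lambda p(a).
\]
We take $\tilde F=F(a)F_0$ on $[a,x_*]$, and $\tilde F=0$ beyond $x_*$.
\end{proof}

\subsection{Transplanting spinors}
Let $\g$ be a simple closed geodesic on $M$, and let $\Sigma$ be a component of $M\setminus\g$. It has two boundary circles if $\g$ is non-separating, and one otherwise. Near each of them choose the collar coordinate $z$ so that $\Sigma$ lies on the side $x<\pi/2$, and attach the infinite cylinder $\{x\geq\pi/2\}$. The result is a punctured Riemann surface $\hat\Sigma$, which we endow with its complete hyperbolic metric. The spin structure of $\Sigma$ extends to $\hat\Sigma$. If $\varepsilon(\g)=-1$, the new cusps are non-trivial.

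This operation is grafting of infinite length. The next lemma is a form of Thurston's comparison between the grafted and the hyperbolic metric, see \cite{Tanigawa}.

\begin{lemma}\label{schwarz}
Let $\rho$ and $\hat\rho$ be the densities of the hyperbolic metrics of $M$ and $\hat\Sigma$. Then $\hat\rho<\rho$ on $\Sigma$. On each new end, in the coordinate $z$, we have $\hat\rho\leq1/x$.
\end{lemma}
\begin{proof}
Attaching funnels to $\Sigma$ gives a complete surface $\Sigma'$ of curvature $-1$, whose metric on $\Sigma$ is that of $M$. Conformally, each funnel is the part $\pi/2\leq x<\pi$ of the attached cylinder. So $\Sigma'$ is a proper open subset of $\hat\Sigma$, and the Schwarz--Pick lemma gives the first claim.

Fix one end. The coordinate $z$ identifies the strip $0<x<\pi$ with the universal cover of $\Sigma'$. The covering map extends, along the attached cylinder, to a holomorphic map from the half-plane $x>0$ to $\hat\Sigma$. The Schwarz--Pick lemma for this map is the second claim.
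\end{proof}

\begin{proposition}\label{graftingProposition}
Let $M$ be a spin hyperbolic surface whose cusps, if any, are non-trivial. Let $\g$ be a simple closed geodesic of length $l$ with $\varepsilon(\g)=-1$. Assume either that $l\leq\pi/2$, or that $\g$ is separating and $l\leq2$. If $\lambda(\hat\Sigma)\leq\Lambda$ for a component $\Sigma$ of $M\setminus\g$, then $\lambda(M)<\Lambda$.
\end{proposition}
\begin{proof}
Since $\varepsilon(\g)=-1$, all Fourier modes along $\g$ satisfy $|k|\geq\pi/l$. We have two cases, in which Lemma \ref{widthLemma} provides the following embedded collars.
\begin{itemize}
\item If $l\leq\pi/2$, then $|k|\geq2$. The collar $0.72\leq x\leq\pi-0.72$ is embedded, because $\cot0.72<1/\sinh(\pi/4)$.
\item If $\g$ is separating and $l\leq2$, then $|k|\geq\pi/2$. The collar $1/2\leq x\leq\pi-1/2$ is embedded, because $\cot(1/2)<1/\sinh(1/2)$.
\end{itemize}
In both cases the collar contains $3/4\leq x\leq b_k$ for every mode $k$. By the \emph{ends} of $\hat\Sigma$ we mean the one or two new regions $\{x\geq3/4\}$. Their complement $\Sigma_0$ is an open subset of both $\hat\Sigma$ and $M$.

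Let $\psi$ be a smooth, compactly supported positive spinor on $\hat\Sigma$ with only finitely many Fourier modes on each end. We define a spinor $T\psi$ on $M$. On $\Sigma_0$ it equals $\psi$. For each end, we replace every mode $F_k$ of $\psi$ by the function $\tilde F_k$ of Proposition \ref{modeReplacement}, and regard the resulting sum as a spinor on the collar of $\g$ in $M$. If there are two ends, we add the two spinors so obtained. Elsewhere $T\psi=0$. The result is Lipschitz and compactly supported.

If $\g$ is non-separating, the two contributions overlap in the collar, but they do not interact. Indeed, the coordinates of the two ends are $z$ and $\pi-z$. So the mode $k$ of the first end has the same dependence on $y$ as the mode $-k$ of the second, and is orthogonal to all its other modes. These two modes are supported in $x\leq b_k$ and in $x\geq\pi-b_{-k}$ respectively. The two sets are disjoint because $b_k+b_{-k}<\pi$.

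Thus, in all cases, the contribution of the collar to $Q_M(T\psi)$ is the sum over the ends of $l\sum_kq_k^{1/\sin x}(\tilde F_k)$. By Proposition \ref{modeReplacement} and Lemma \ref{schwarz}, for each end
\[
\sum_kq_k^{1/\sin x}(\tilde F_k)\leq\sum_kq_k^{1/x}(F_k)\leq\frac1l\int_{x\geq3/4}\left(\hat\rho^{-1}|2\partial_{\bar z}f|^2-\Lambda^2\hat\rho|f|^2\right)dxdy,
\]
where $\psi=f(dz)^{1/2}$. On $\Sigma_0$ we use $\hat\rho<\rho$. Fixing a closed coordinate disc $K\subset\Sigma_0$, we obtain
\begin{equation}\label{transplant}
Q_M(T\psi)\leq Q_{\hat\Sigma}(\psi)-\Lambda^2\int_K(\rho-\hat\rho)|f|^2dxdy.
\end{equation}

All cusps of $\hat\Sigma$ are non-trivial, so its spectrum is discrete. By hypothesis, $\D^-\D^+$ has an eigenspinor $\psi_\infty$ on $\hat\Sigma$ with $Q_{\hat\Sigma}(\psi_\infty)\leq0$. It is real-analytic, so it does not vanish identically on $K$. Approximate it in the graph norm of $\D$ by compactly supported smooth spinors $\psi_n$. We may assume that each $\psi_n$ has finitely many modes on the ends: truncate its Fourier series there, and interpolate with a cut-off function in $0.72<x<3/4$. For $\psi=\psi_n$, the right-hand side of \eqref{transplant} has a negative limit. Hence $Q_M$ takes a negative value.
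\end{proof}

\section{Surfaces without short geodesics}\label{sectionThick}
\subsection{Test spinors}
We use explicit spinors supported in a disc, in a cusp, or in a collar.

\begin{lemma}\label{testLemma}
A spin hyperbolic surface $M$ has $\lambda(M)<2$ if it contains any of the following:
\begin{enumerate}
\item an embedded open disc of radius $R$, with $\cosh R\geq9/5$;
\item an embedded horoball neighbourhood of a cusp, of area at least $5\pi/3$;
\item a simple closed geodesic $\g$ with $\varepsilon(\g)=1$ and $w(\g)>\pi/4$;
\item a separating simple closed geodesic of length $l\in[2,\pi]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the disc model we have $\rho=2/(1-s)$ with $s=|z|^2$. The radius with $\cosh R=9/5$ corresponds to $s=U:=2/7$. For $f=(U-s)_+$, the Rayleigh quotient is
\[
\frac{\int_0^Us(1-s)ds}{\int_0^U(U-s)^2(1-s)^{-1}ds}\leq\frac{U^2/2-U^3/3}{U^3/3+U^4/12}=\frac{119}{30}<4.
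\]

(2) We may assume that the cusp is non-trivial. With $y\in\RR/2\pi\ZZ$, the region $x>6/5$ has area $5\pi/3$. On it take $f=\sqrt x\,(x-\frac65)e^{-3x/4}e^{-iy/2}$. With $t=x-6/5$, the quotient is
\[
\frac{\int_0^\infty(\frac65+\frac65t-\frac14t^2)^2e^{-3t/2}dt}{\int_0^\infty t^2e^{-3t/2}dt}=\frac{563}{150}<4.
\]

(3) On a collar, $dr=\rho\,dx$. For $f=F(r)e^{-iky}$, formula \eqref{norms} becomes
\begin{equation}\label{collarNorms}
\|\psi\|^2=l\int|F|^2dr,\qquad \|\D\psi\|^2=l\int\left|\frac{dF}{dr}+\frac{kF}{\cosh r}\right|^2dr.
\end{equation}
Take $F=\cos(\pi r/2w)$ on $|r|<w=w(\g)$. The cross term is odd in $r$, so
\begin{equation}\label{collarBound}
\lambda(M)^2\leq\left(\frac{\pi}{2w(\g)}\right)^2+k^2,\qquad
k=\begin{cases}0&\text{if }\varepsilon(\g)=1,\\ \pi/l&\text{if }\varepsilon(\g)=-1.\end{cases}
\end{equation}
This proves the claim in case (3).

(4) By Lemma \ref{widthLemma}, the half-width is at least $W(l):=\arcsinh(1/\sinh(l/4))$. So it suffices to show that $(\pi/2W)^2+(\pi/l)^2<4$ on $[2,\pi]$. From $W'=-\frac14\sinh W$ we get
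\[
(W^{-2})''=\frac{\sinh W\,(3\sinh W-W\cosh W)}{8W^4}.
\]
This is positive, since $W<3/2$ on our interval. The function to be bounded is therefore convex, and we only need its values at the endpoints. As $W(2)>1.4$ and $W(\pi)>0.98$, they are less than $3.73$ and $3.57$.
\end{proof}

\begin{definition}
A hyperbolic surface \emph{has no short geodesics} if all its simple closed geodesics are longer than $\pi/2$, and all the separating ones are longer than $\pi$.
\end{definition}

\subsection{Surfaces with cusps}
\begin{proposition}\label{cuspedCase}
Let $M$ be a spin hyperbolic surface with at least one cusp and no short geodesics. If $M$ is not a thrice-punctured sphere, then $\lambda(M)<2$.
\end{proposition}
\begin{proof}
Fix a cusp, and let $l_1\leq l_2$ be given by Lemma \ref{widthLemma}(2). They are not both zero, since $M$ is not a thrice-punctured sphere. If $l_1=0$, the second geodesic is separating, so the area of the maximal horoball exceeds $2+2\cosh(\pi/2)>7$. If $l_1>0$, it exceeds $4\cosh(\pi/4)>5.29>5\pi/3$. We conclude by Lemma \ref{testLemma}(2).
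\end{proof}

\subsection{Closed surfaces}
Here we examine the shortest loops at a point of maximal injectivity radius, an idea which goes back to Yamada \cite{Yamada}. We need the two-dimensional $\log(2k-1)$ theorem of He.

\begin{theorem}[\cite{He}]\label{heTheorem}
If $g_1,\dots,g_n$ freely generate a Fuchsian group and $z\in\HH$, then
\[
\sum_{j=1}^n\arccos\tanh\frac{d(z,g_jz)}2\leq\frac\pi2.
\]
\end{theorem}

\begin{proposition}\label{closedCase}
A closed spin hyperbolic surface $M$ with no short geodesics has $\lambda(M)<2$.
\end{proposition}
\begin{proof}
Let $p$ be a point where the injectivity radius attains its maximum $R$, and let $\tilde p\in\HH$ be a lift. By Lemma \ref{testLemma}(1) we may assume that
\begin{equation}\label{smallRadius}
\cosh R<\tfrac95,\qquad\text{hence}\qquad \sinh^2R<2.24,\qquad 2R<\pi.
\end{equation}
Every simple closed geodesic $\g$, of length $l$, satisfies
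\begin{equation}\label{wideCollars}
\sinh w(\g)\sinh(l/2)>\cosh(\pi/4).
\end{equation}
Indeed, in case (a) of Lemma \ref{widthLemma} the left-hand side exceeds $2$. In case (b), the boundary of the torus is a separating geodesic, so $c>\pi$.

\emph{There are at least three geodesic loops of length $2R$ at $p$}, counted without orientation. To see this, recall that an element $\g$ of translation length $l$ moves a point at signed distance $r$ from its axis by an amount $d$ with
\begin{equation}\label{displacement}
\sinh^2(d/2)=\sinh^2(l/2)(1+\sinh^2r).
\end{equation}
Along a unit speed geodesic we have $(\sinh r)''=\sinh r$. So \eqref{displacement} is strictly convex along every geodesic other than the axis, and its gradient vanishes on the axis. Suppose that there were at most two shortest loops. We could then choose a geodesic from $\tilde p$, different from their axes, along which neither displacement has negative initial derivative. The injectivity radius would increase along it, which is impossible.

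Choose three such loops. Each consists of two radii of the embedded disc of radius $R$ around $p$. No two have the same midpoint, since three discs with disjoint interiors cannot touch at one point. So the loops are simple and meet only at $p$. Let $N$ be a regular neighbourhood of their union.

\emph{Some component of $M\setminus N$ is a disc.} Otherwise $\pi_1(N)$ injects in $\pi_1(M)$, and the three loops freely generate a Fuchsian group. Theorem \ref{heTheorem} then gives $\arccos\tanh R\leq\pi/6$. This means $\cosh R\geq2$, against \eqref{smallRadius}.

This disc corresponds to a geodesic polygon whose sides are our loops. It has at least three sides, because there are no geodesic monogons or bigons in $\HH$. Name the loops $a,b,c$, and read the six half-edges in their cyclic order around $p$. Up to symmetry there are five possibilities. We list them with the numbers of sides of the boundary components of $N$.
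\[
\begin{array}{c|ccccc}
\text{cyclic order}&abbacc&aabbcc&ababcc&abacbc&abcabc\\ \hline
\text{genus of }N&0&0&1&1&1\\
\text{sides}&1,1,2,2&1,1,1,3&1,5&2,4&3,3
\end{array}
\]
The first is excluded, as it has no boundary component with three or more sides. We show that the next three are impossible as well.

\emph{The order $aabbcc$.} The disc is an equilateral triangle of side $2R$. Its angles $\alpha$ satisfy $\sin(\alpha/2)=1/(2\cosh R)$. Each of the other three sectors at $p$ is bounded by the two ends of a single loop, and one of them has angle $\beta\leq2\pi/3-\alpha$. That loop is freely homotopic to a simple closed geodesic of length $l$, where $\cosh(l/2)=\cosh R\sin(\beta/2)$ by the trirectangle formula \cite[Chapter 2]{Buser}. Hence
\[
\cosh\frac l2\leq\cosh R\,\sin\left(\frac\pi3-\frac\alpha2\right)=\frac{\sqrt{12\cosh^2R-3}-1}4<\frac54<\cosh\frac\pi4.
\]
This contradicts $l>\pi/2$.

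\emph{The order $ababcc$.} The disc is the pentagon. Its union with $N$ is a one-holed torus whose boundary is homotopic to the loop $c$. So $M$ has a separating simple closed geodesic of length at most $2R<\pi$, a contradiction.

\emph{The order $abacbc$.} The disc is the quadrilateral with sides $a,b,c,b$. Thus $c$ is conjugate to $a^{\pm1}$, and both loops are freely homotopic to one simple closed geodesic $\g$, of length $l$. The elements $a$ and $c$ are primitive and $c\neq a^{\pm1}$, so their axes are distinct lifts of $\g$. By \eqref{displacement}, they lie at the same distance $r$ from $\tilde p$. Therefore $w(\g)\leq r$, and \eqref{wideCollars} gives
\[
\sinh^2R=\sinh^2\frac l2+\sinh^2\frac l2\,\sinh^2r>\sinh^2\frac\pi4+\cosh^2\frac\pi4>2.5.
\]
This contradicts \eqref{smallRadius}.

\emph{The order $abcabc$.} The disc is a triangle, so $c=ab$ for suitable orientations. The loops $a$ and $b$ cross exactly once, so their axes cross. By Lemma \ref{crossingLemma}, one of the three loops is freely homotopic to a simple closed geodesic $\g$ with $\varepsilon(\g)=1$. Its length is at most $2R$. By \eqref{smallRadius} and \eqref{wideCollars},
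\[
\sinh w(\g)>\frac{\cosh(\pi/4)}{\sqrt{2.24}}>0.88>\sinh\frac\pi4.
\]
Lemma \ref{testLemma}(3) now gives $\lambda(M)<2$.
\end{proof}

\section{Applications}\label{sectionApplications}
\subsection{The sharp upper bound}
\begin{proof}[Proof of Theorem \ref{mainTheorem}]
The bounds on $\Lambda$ are Proposition \ref{enclosure}. Let $M$ have genus $g$ and $n$ cusps. We argue by induction on $3g-3+n$. If some cusp is trivial, then $\lambda(M)=0$, so assume that all cusps are non-trivial. If $3g-3+n=0$, then $M=Y$. In all other cases we must prove that $\lambda(M)<\Lambda$.

Suppose first that $M$ has a simple closed geodesic $\g$ which has length at most $\pi/2$, or which is separating and has length at most $2$. If $\varepsilon(\g)=-1$, take a component $\Sigma$ of $M\setminus\g$. The number $3g-3+n$ is smaller for $\hat\Sigma$ than for $M$, so $\lambda(\hat\Sigma)\leq\Lambda$ by induction. Proposition \ref{graftingProposition} gives $\lambda(M)<\Lambda$. If $\varepsilon(\g)=1$, then Lemma \ref{widthLemma} shows that $\sinh w(\g)>1$. Hence $w(\g)>\pi/4$, and $\lambda(M)<2$ by Lemma \ref{testLemma}(3).

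If $M$ has a separating simple closed geodesic with length in $[2,\pi]$, then $\lambda(M)<2$ by Lemma \ref{testLemma}(4). In the remaining case $M$ has no short geodesics, and $\lambda(M)<2$ by Propositions \ref{cuspedCase} and \ref{closedCase}. Since $2<\Lambda$, the proof is complete.
\end{proof}

\subsection{The bass note spectrum}
In fixed genus, the next statement is a special case of Pf\"affle's convergence theorem \cite{Pfaffle}. We include the short localization argument, which is in the spirit of \cite{Bar}.

\begin{lemma}\label{pinchingLemma}
For $t>0$, let $M_t$ be a closed spin hyperbolic surface with a pants decomposition whose geodesics all have length $t$ and $\varepsilon=-1$. Then $\lambda(M_t)\to\Lambda$ as $t\to0$.
\end{lemma}
\begin{proof}
By Theorem \ref{mainTheorem}, only a lower bound is needed. On each collar put $L=t\cosh r$, the length of the equidistant curve. The regions $\{L<1\}$ are embedded and disjoint by the collar theorem \cite[Chapter 4]{Buser}. On them, $V:=k/\cosh r$ satisfies $|V|\geq\pi/L>\pi$ and $|V'|\leq|V|$ for every mode $k$. So, for $F$ supported in $\{L<1\}$,
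\[
\int|F'+VF|^2dr=\int\left(|F'|^2+(V^2-V')|F|^2\right)dr\geq(\pi^2-\pi)\int|F|^2dr.
\]
By \eqref{collarNorms}, and since $\pi^2-\pi>\Lambda^2$, the form $Q_{M_t}$ is non-negative on spinors supported in these regions.

Fix a small $\delta>0$, and let $t<\delta$. Choose functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_2=1$ on $\{L\leq\delta\}$ and $\chi_2$ is supported in $\{L<1\}$. As $|\nabla\log L|\leq1$, they can be taken with gradients $O(1/|\log\delta|)$. For every positive spinor $\psi$,
\[
Q_{M_t}(\psi)=Q_{M_t}(\chi_1\psi)+Q_{M_t}(\chi_2\psi)-\int\left(|\nabla\chi_1|^2+|\nabla\chi_2|^2\right)|\psi|^2.
\]
The support of $\chi_1$ is a disjoint union of compact sets, one in each pair of pants. As $t\to0$, each of them converges smoothly, with its spin structure, to a compact part of $Y$. Hence $Q_{M_t}(\chi_1\psi)\geq-o(1)\|\chi_1\psi\|^2$, uniformly in $\psi$. It follows that
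\[
\liminf_{t\to0}\lambda(M_t)^2\geq\Lambda^2-O(|\log\delta|^{-2}),
\]
and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bassTheorem}]
By Theorem \ref{mainTheorem}, all gaps lie in $[0,\Lambda)$. The value $0$ occurs in each genus, since odd spin structures carry harmonic spinors \cite{Atiyah}.

Fix a pants decomposition of the closed surface of genus $g$, and give each pair of pants the spin structure of $Y$. These structures are non-trivial on all boundary circles, so they can be glued to a spin structure on the closed surface. Keeping it fixed, we regard $\lambda$ as a continuous function on Teichm\"uller space, which is connected. By Lemma \ref{pinchingLemma}, its supremum is $\Lambda$.

Now take two simple closed curves which cross once. By Lemma \ref{crossingLemma}, there is a simple closed curve $\g$ with $\varepsilon(\g)=1$. When $\g$ is pinched we have $w(\g)\to\infty$, so $\lambda\to0$ by \eqref{collarBound}. The intermediate value theorem shows that every number in $(0,\Lambda)$ is a gap.
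\end{proof}

\subsection{Variable curvature}
\begin{proof}[Proof of Theorem \ref{curvatureTheorem}]
We use the maximum principle as in \cite{QSW}. Write the metric as $e^{2\sigma}g_0$, with $g_0$ hyperbolic. At a minimum point of $\sigma$, its curvature is at most $-e^{-2\sigma}$. Since the curvature is at least $-1$, we get $\sigma\geq0$. By \eqref{norms}, the gap of $e^{2\sigma}g_0$ is at most that of $g_0$, which is less than $\Lambda$ by Theorem \ref{mainTheorem}. The constant is optimal in each genus by Theorem \ref{bassTheorem}.
\end{proof}

\end{document}
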